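\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\qed}{\hspace{0.1in}\rule{1.5mm}{3.5mm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\def\proof{\smallskip\noindent{\it Proof.} }
\def\e{\varepsilon}
\def\bZ{{\mathbb Z}}
\def\bQ{{\mathbb Q}}
\def\bR{{\mathbb R}}
\def\bC{{\mathbb C}}
\def\Qbar{\overline{\mathbb Q}}
\def\cA{{\mathcal A}}
\def\cH{{\mathcal H}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cT{{\mathcal T}}
\def\matd{{\rm Mat}_{d\times d}}
\def\hA{\widehat{A}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\detp}{det^{+}}

\begin{document}
\title{The Determinant Conjecture implies a uniform Strong Approximation Conjecture}
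\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}\hskip 0.2in
Let $G\rhd G_1\rhd G_2\rhd\dots$ be a chain of normal subgroups with trivial
intersection in a finitely generated group, and let $A\in\matd(\bC G)$.
L\"uck's Strong Approximation Conjecture predicts that the von Neumann
dimension of $\ker A$ is the limit of the corresponding dimensions over
$G/G_n$. Elek proved this for amenable groups and Jaikin-Zapirain for sofic
quotients. We prove it whenever the quotients satisfy the Determinant
Conjecture. We also obtain a rate of convergence that does not depend on the
coefficients of $A$, which is new even for residually finite groups. For finite
graph approximations we prove a version over every field of characteristic
$p$, with an extra error that tends to zero with $1/p$, again independently of
the coefficients.

\section{Introduction}

We begin with the conjecture and the cases in which it is known. Let $G$ be a
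finitely generated group. A matrix $A\in\matd(\bC G)$ acts on $l^2(G)^d$ by left
convolution, and $\dim_G(\ker A)$ denotes the von Neumann trace of the
projection onto its kernel. Given normal subgroups
$G\rhd G_1\rhd G_2\rhd\dots$ with trivial intersection, write $A_n$ for the
image of $A$ over $G/G_n$. The Strong Approximation Conjecture
\cite[Chapter 13]{Luck} is the equality
\begin{equation}\label{sac}
\dim_G(\ker A)=\lim_{n\to\infty}\dim_{G/G_n}(\ker A_n)\,.
\end{equation}

For rational coefficients, L\"uck \cite{Luck2} proved (\ref{sac}) when the
quotients are finite. Schick \cite{Schick} showed that it is enough for them to
satisfy the Determinant Conjecture, which says that integral matrices have
modified Fuglede--Kadison determinant at least $1$. Sofic groups have this
property by Elek and Szab\'o \cite{ES}. Algebraic coefficients were treated by
Dodziuk, Linnell, Mathai, Schick and Yates \cite{DLM} and by Thom \cite{Thom},
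who apply the determinant bound to all Galois conjugates at once.

This method does not reach transcendental coefficients. For arbitrary complex
matrices, (\ref{sac}) was proved for torsion-free elementary amenable groups in
\cite{DLM}, for amenable groups by Elek \cite{Elek}, and for sofic quotients by
Jaikin-Zapirain \cite{Jaikin}. By a different method, Jaikin-Zapirain and
L\'opez-\'Alvarez \cite{JL} settled the case of locally indicable $G$. The
theorem of \cite{Jaikin} is the closest to ours. It concerns one fixed matrix,
its proof depends on the finite models provided by soficity, and it gives no
rate of convergence.

The aim of this paper is to go beyond that theorem in three ways. Suppose that
$A$ has $m$ non-zero coefficients, all on group elements of length at most $w$.
First, we prove (\ref{sac}) assuming only that the quotients satisfy the
Determinant Conjecture. Second, if $G_n$ has no non-trivial element of length at
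most $(2k+1)w$, we prove that
$$|\dim_G(\ker A)-\dim_{G/G_n}(\ker A_n)|\leq \frac{C\,d}{(\log k)^{c}}\,,$$
where $C,c>0$ depend on $m$ alone. Thus the convergence is uniform over all
complex matrices of a given size and support. The same holds for sofic
approximations. Third, over any field of characteristic $p$, the normalized
kernel dimensions along sofic approximations converge up to an error
$Cd(\log p)^{-c}$. Boschheidgen and Jaikin-Zapirain \cite{BJ} have an estimate of
this kind for the reductions of a fixed matrix over a number ring; their constant
depends on the number field and on the size of the coefficients.

The Determinant Conjecture is false for some groups \cite{OAI}, and we do not
prove (\ref{sac}) for all groups. Nor do we know a non-sofic group that satisfies
the Determinant Conjecture. However, our proof works for characters, in
particular for invariant random subgroups. There the hypothesis is strictly
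weaker than soficity, by a theorem of Manzoor \cite{Manzoor}. Exact convergence
in a fixed positive characteristic is not addressed.

In the proof we replace the coefficients of $A$ by rectangular integer matrices
of controlled size, and show that this hardly changes the normalized rank.
Truncating a polynomial ring in this way is related to the natural extensions of
rank functions in \cite{Jaikin}. On a finite graph the ranks are compared by
counting, with an argument similar to those used for interference channels
\cite{WSV}. In a von Neumann algebra there is nothing to count. Its place is
taken by a determinant inequality for flags (Proposition \ref{flag}), combined
with Korkine--Zolotarev reduction along a one-parameter family of norms. The
resulting integer matrix is then handled by L\"uck's original argument.

\section{Preliminaries}

Throughout, $G$ is a group with a finite symmetric generating set $S$. We use the
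following notation.
\begin{enumerate}
\item $C_G$ is the Cayley graph, in which the edge $\gamma\to s\gamma$ has color
$s\in S$, and $w(\gamma)$ is the word length of $\gamma$.
\item Let $K$ be a field and $A=\sum_\gamma A_\gamma\gamma\in\matd(KG)$. The
propagation $w(A)$ is the largest $w(\gamma)$ with $A_\gamma\neq0$. We say that
$A$ has {\it $m$ terms} if the matrices $A_\gamma$ have $m$ non-zero entries in
total. If $K=\bC$ and $\sigma\in{\rm Aut}(\bC)$, then $A^\sigma$ is obtained by
applying $\sigma$ to the coefficients.
\item $\cN$ is a von Neumann algebra with a faithful normal tracial state $\tau$,
and $\cH=L^2(\cN,\tau)$. Matrices over $\cN$ act on the left on the spaces
$\cH^a$. All subspaces of $\cH^a$ are closed and invariant under the right
action of $\cN$, and all operators commute with this action. The trace $\Tr$
and the dimension are normalized by $\dim\cH=1$. The rank $\rk Z$ is the
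dimension of the closure of the image of $Z$.
\item $\mu_Z$ is the spectral measure of $Z^*Z$ with respect to $\Tr$, and
$$\log\detp Z=\frac12\int_{(0,\infty)}\log x\,d\mu_Z(x)\,.$$
We have $\detp Z=\detp Z^*$. For an operator from a subspace to itself, $\det$ is
the Fuglede--Kadison determinant. It equals $\detp$ on injective operators. It is
multiplicative, it is monotone on positive operators, and on a block triangular
operator it is the product of the determinants of the diagonal blocks
(see \cite[Section 3.2]{Luck} and \cite[Section 2]{HS}).
\end{enumerate}

\begin{definition}
A unital $*$-subring $\cA\subset\cN$ is {\bf arithmetic} if $\tau$ is real on
$\cA$ and $\detp Z\geq1$ for every matrix $Z$ over $\cA$.
\end{definition}

For a finite set $V$, the integer $V\times V$ matrices form an arithmetic ring
with respect to the normalized trace. Indeed, the product of the non-zero
eigenvalues of $Z^*Z$ is a positive integer.

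A {\it character} of $G$ is a positive definite class function $\tau$ with
$\tau(1)=1$. The GNS construction turns it into a pair $(\cN,\tau)$, so
$\dim_\tau(\ker A)$ is defined. We call $\tau$ arithmetic if the image of $\bZ G$
in $\cN$ is arithmetic; such characters are studied in \cite{BalS}. The indicator
function of a normal subgroup $N$ is arithmetic exactly when $G/N$ satisfies the
Determinant Conjecture, and it gives the dimension $\dim_{G/N}$. An invariant
random subgroup $\Gamma$ gives the character
$\gamma\mapsto{\rm Prob}(\gamma\in\Gamma)$.

The next two lemmas are known \cite{Luck2,Schick,BalS}. We include the proofs
because we need the constants.

\begin{lemma}\label{local}
Let $Z$ be a matrix with $a$ columns over an arithmetic ring. If $\|Z\|\leq M$,
$M\geq e$, and $k\geq M^8$ is an integer, then
$$0\leq \Tr\big((1-M^{-2}Z^*Z)^k\big)-\dim(\ker Z)\leq \frac{9a\log M}{\log k}\,.$$
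\end{lemma}
\proof
The middle term is $\int_{(0,M^2]}(1-x/M^2)^k\,d\mu_Z$. Put $\eta=k^{-1/4}$. Since
$\detp Z\geq1$, we have $\mu_Z((0,\eta])\log(1/\eta)\leq 2a\log M$. So the interval
$(0,\eta]$ contributes at most $8a\log M/\log k$. For $x>\eta$ the integrand is at
most $e^{-k\eta/M^2}\leq e^{-\sqrt k}\leq1/\log k$. \qed

\begin{lemma}\label{closed}
A pointwise limit $\tau$ of arithmetic characters $\tau_j$ is arithmetic.
\end{lemma}
\proof
Let $Z$ be a matrix over $\bZ G$. Its spectral measures $\mu_j$ are supported in a
common interval $[0,M^2]$ and converge weakly to its spectral measure $\mu$ for
$\tau$. The bound in Lemma \ref{local} is uniform in $j$, so
$\mu_j(\{0\})\to\mu(\{0\})$. Hence the measures still converge weakly after the
atoms at $0$ are removed. The logarithm is upper semicontinuous and bounded above
on $[0,M^2]$, so the inequality $\detp Z\geq1$ passes to the limit. \qed

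\section{Graph convergence and uniform approximation}\label{s3}

We use the colored graphs of \cite{Elek}. Let $B$ be a finite graph whose
directed edges are colored by $S$, so that opposite edges have inverse colors and
the edges leaving any one vertex have distinct colors. A vertex $x$ is
{\it $R$-similar} if there is a color preserving isomorphism $\phi^x$ from the
$R$-ball around $1$ in $C_G$ onto the $R$-ball around $x$, with $\phi^x(1)=x$. Let
$\delta_R(B)$ be the proportion of vertices that are not $R$-similar. A sequence
$\{B_n\}$ {\it converges} to $C_G$ if $\delta_R(B_n)\to0$ for every $R$.

F{\o}lner sets and Cayley graphs of residual chains of finite quotients are
examples. A convergent sequence exists exactly when $G$ is sofic, and then $G$
satisfies the Determinant Conjecture \cite{ES}.

Let $A\in\matd(KG)$. For $w(\gamma)\leq w(A)$, let $u_\gamma$ be the
$V(B)\times V(B)$ matrix that sends the basis vector of $x$ to that of
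$\phi^x(\gamma)$ if $x$ is $w(A)$-similar, and to $0$ otherwise. A path is
determined by its colors and its last vertex, so $u_\gamma$ is a partial
permutation matrix. Put
$$T_B(A)=\sum_\gamma A_\gamma\otimes u_\gamma\,,\qquad
\dim_B(\ker A)=\frac{\dim_K\ker T_B(A)}{|V(B)|}\,.$$
Our main result is the following.

\begin{theorem}\label{main}
For every $m\geq1$ there are constants $C,c>0$ with the following property. Let
$G$ be a finitely generated group, let $k\geq2$ be an integer, let $K$ be a field
whose characteristic is zero or at least $k$, and let $A\in\matd(KG)$ have $m$
terms. Put $\e_k=C(\log k)^{-c}$ and $R=(2k+1)w(A)$.
\begin{itemize}
\item[(a)] If $K=\bC$ and $G$ satisfies the Determinant Conjecture, then for
every colored graph $B$,
$$|\dim_B(\ker A)-\dim_G(\ker A)|\leq d\,(\e_k+\delta_R(B))\,.$$
\item[(b)] If $K=\bC$ and $\tau,\tau'$ are arithmetic characters of $G$, then
$$|\dim_\tau(\ker A)-\dim_{\tau'}(\ker A)|\leq
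d\Big(\e_k+2^k\max_{w(\gamma)\leq R}|\tau(\gamma)-\tau'(\gamma)|\Big)\,.$$
\end{itemize}
Moreover, there is $A'\in\matd(\Qbar G)$, depending only on $A$ and $k$, such that:
\begin{itemize}
\item[(c)] If $G$ satisfies the Determinant Conjecture, then for every colored
graph $B$,
$$|\dim_B(\ker A)-\dim_G(\ker A')|\leq d\,(\e_k+\delta_R(B))\,.$$
\item[(d)] If $K=\bC$, then for every arithmetic character $\tau$ and every
$\sigma\in{\rm Aut}(\bC)$,
$$|\dim_\tau(\ker A^\sigma)-\dim_\tau(\ker A')|\leq d\,\e_k\,.$$
\end{itemize}
\end{theorem}

We draw the consequences before turning to the proof.

\begin{corollary}
Let $G\rhd G_1\rhd G_2\rhd\dots$ be normal subgroups with trivial intersection,
and suppose that every $G/G_n$ satisfies the Determinant Conjecture. Then
(\ref{sac}) holds for all $A\in\matd(\bC G)$. If $A$ has $m$ terms and $G_n$ has no
non-trivial element of length at most $(2k+1)w(A)$, then
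$$|\dim_G(\ker A)-\dim_{G/G_n}(\ker A_n)|\leq d\,\e_k\,.$$
\end{corollary}
\proof
The indicator functions of the $G_n$ are arithmetic. By Lemma \ref{closed}, so is
their limit, the indicator function of $\{1\}$. Now apply (b). \qed

\medskip
In the same way, (b) gives convergence along any pointwise convergent sequence of
arithmetic characters. This includes weakly convergent sequences of invariant
random subgroups that satisfy the Determinant Conjecture.

\begin{corollary}
Let $G$ be sofic.
\begin{itemize}
\item[(i)] If $\{B_n\}$ converges to $C_G$ and $\Sigma\subset G$ is finite, then
$\dim_{B_n}(\ker A)$ tends to $\dim_G(\ker A)$ uniformly over all
$A\in\matd(\bC G)$ supported in $\Sigma$.
\item[(ii)] Let $K$ have characteristic $p>0$ and let $A\in\matd(KG)$ have $m$
terms. There is $A'\in\matd(\Qbar G)$ such that, for every sequence $\{B_n\}$
converging to $C_G$, all limit points of $\dim_{B_n}(\ker A)$ lie within
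$Cd(\log p)^{-c}$ of $\dim_G(\ker A')$.
\end{itemize}
\end{corollary}
\proof
In (i) we have $m\leq d^2|\Sigma|$ and $w(A)$ is bounded, so (a) applies
uniformly. For (ii), use (c) with $k=p$. \qed

\medskip
For sofic groups the next corollary is due to Jaikin-Zapirain \cite{Jaikin}.

\begin{corollary}
Let $G$ satisfy the Determinant Conjecture and let $A\in\matd(\bC G)$.
\begin{itemize}
\item[(i)] $\dim_G(\ker A^\sigma)=\dim_G(\ker A)$ for every
$\sigma\in{\rm Aut}(\bC)$.
\item[(ii)] Every eigenvalue of $A$ on $l^2(G)^d$ is algebraic over the field
generated by the coefficients of $A$.
\item[(iii)] $\dim_G(\ker A)$ is a limit of kernel dimensions of matrices over
$\Qbar G$. In particular, the strong Atiyah Conjecture for $G$ over $\Qbar$
implies the one over $\bC$.
\end{itemize}
\end{corollary}
\proof
Letting $k\to\infty$ in (d) gives (i) and (iii). Suppose that an eigenvalue
$\lambda$ is transcendental over the field of coefficients. Then $\lambda$ has
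infinitely many images under the automorphisms of $\bC$ that fix this field. By
(i), they are all eigenvalues, with eigenspaces of the same positive dimension.
This is impossible, because eigenspaces for distinct eigenvalues are linearly
independent, so their dimensions add up to at most $d$. \qed

\section{Flags and linear forms}

In this section and the next two, $\cA$ is an arithmetic ring. The following
proposition extends the inequality $\detp Z\geq1$ to a descending sequence of
kernels.

\begin{proposition}\label{flag}
Let $Z_0,\dots,Z_n$ be matrices over $\cA$ with $a$ columns. Put $F_{-1}=\cH^a$ and
$F_i=F_{i-1}\cap\ker Z_i$. Then
$$\prod_{i=0}^n\detp(Z_i|_{F_{i-1}})\geq1\,.$$
\end{proposition}
\proof
Let $P_i$ be the projection onto $W_i=F_{i-1}\ominus F_i$, and put $X_j=Z_j^*Z_j$.
As $Z_j$ vanishes on $F_j$, we have
\begin{equation}\label{tri}
X_j=X_j(P_0+\dots+P_j)=(P_0+\dots+P_j)X_j\,.
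\end{equation}
The compression $D_i$ of $X_i$ to $W_i$ is positive and injective, and
$\det D_i=\detp(Z_i|_{F_{i-1}})^2$.

For $N>n$ define $\cT$ on $(\cH^a)^N$ by
$$(\cT\xi)_l=\sum_{j=0}^nX_j\,\xi_{l-j}\qquad(1\leq l\leq N)\,,$$
where $\xi_l=0$ for $l\leq0$. This is a matrix over $\cA$, and its norm is at most
$\beta=1+\sum_j\|X_j\|$. Both $\cT$ and $\cT^*$ vanish on $F_n^N$, so we may discard
that subspace.

Give the input $P_i\xi_\nu$ the label $(\nu,i)$. By (\ref{tri}), the output
$P_i(\cT\xi)_l$ is zero for $l\leq i$, and we discard it. For
$1\leq\nu\leq N-i$, give the output $P_i(\cT\xi)_{\nu+i}$ the label $(\nu,i)$. By
(\ref{tri}) it equals
$$D_iP_i\xi_\nu+\sum_{i'<i}P_iX_iP_{i'}\xi_\nu+\sum_{j>i}P_iX_j\,\xi_{\nu+i-j}\,.$$
So in the lexicographic order of the labels, $\cT$ is lower triangular with the
operators $D_i$ on the diagonal. Separating the labels with $\nu\leq N-n$ from the
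others, we get
$$\cT=\begin{pmatrix}\cT_1&0\\ *&\cT_2\end{pmatrix}.$$
Here $\cT_1$ is square, injective, and
$\det\cT_1=\prod_i(\det D_i)^{N-n}$. The domain of $\cT_2$ has dimension at most $na$.
The image of $\cT_2$ is dense, because its restriction to the inputs whose labels
occur as outputs is square and triangular with injective diagonal blocks.

Write $\cT_2=|\cT_2^*|U$ with $UU^*=1$. Replacing $\cT_2$ by $|\cT_2^*|$ does not
change $\cT\cT^*$, and it makes $\cT$ square, triangular and injective. Therefore
$$1\leq\detp\cT=\det\cT_1\cdot\det|\cT_2^*|\leq\beta^{na}\prod_{i=0}^n(\det D_i)^{N-n}.$$
Take $(N-n)$-th roots and let $N\to\infty$. \qed

\begin{definition}
A row vector $\theta\in K^n$ is {\bf $H$-independent} if $\theta v\neq0$ for every
non-zero $v\in\bZ^n$ whose entries have absolute value at most $H$.
\end{definition}

Suppose that $Y_1,\dots,Y_n$ are ordinary integer matrices and that
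$\theta_1,\dots,\theta_n\in\bC$ are linearly independent over $\bQ$. Then the matrix
obtained by stacking the $Y_j$ has rank at most $n\cdot\rk(\sum\theta_jY_j)$. Our
main tool is a quantitative form of this fact over an arithmetic ring.

\begin{theorem}\label{forms}
Let $Z_0$ be a matrix over $\cA$ with $a$ columns, and let $F=\ker Z_0$. Let
$Y_1,\dots,Y_n$ be $b\times a$ matrices over $\cA$, and let
$Y:\cH^a\to\bC^n\otimes\cH^b$ be the operator with these components. Assume that
$\|Z_0\|,\|Y\|\leq M$, where $M\geq2$. Let $H>1$, let $\theta\in\bC^n$ be
$nH$-independent, and write $\theta Y=\sum_j\theta_jY_j$. Then the ranks
$\rho=\rk(Y|_F)$ and $r=\rk(\theta Y|_F)$ satisfy
$$\rho\leq nr+\frac{n^2r+3a\log M}{\log H}\,.$$
\end{theorem}

\section{The inductive step}

We keep the notation of Theorem \ref{forms}. For $L\geq0$, consider the Hermitian
form
$$\omega_L(v)=|v|^2+L|\theta v|^2+L|\bar\theta v|^2$$
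on $\bC^n$. Its matrix is real, so it is the complexification of a Euclidean
structure on $\bR^n$. For a sublattice $\Lambda\subseteq\bZ^n$, let
$\vol_L(\Lambda)$ be its covolume in its real span for this structure. The zero
lattice has covolume $1$.

\begin{lemma}\label{lattice}
There are numbers $0=L_0\leq L_1\leq\dots\leq L_n$, sublattices
$\bZ^n=\Lambda_0\supset\dots\supset\Lambda_n=0$ and homomorphisms
$p_i:\bZ^n\to\bZ$ such that $p_i(\Lambda_{i-1})=\bZ$,
$\Lambda_i=\Lambda_{i-1}\cap\ker p_i$, and the norm $h_i$ of $p_i$ on the span of
$\Lambda_{i-1}$, with respect to $\omega_{L_i}$, satisfies
\begin{equation}\label{hi}
\log H\leq\log(1/h_i)\leq\log H+n\,.
\end{equation}
The numbers $\alpha_i=\vol_{L_i}(\Lambda_{i-1})/\vol_{L_{i-1}}(\Lambda_{i-1})$ satisfy
\begin{equation}\label{prod}
\prod_{i=1}^n\alpha_ih_i=1\,.
\end{equation}
\end{lemma}
\proof
For $\Lambda\neq0$, let $h(\Lambda,L)$ be the least norm of a non-zero element of
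the dual lattice $\Lambda^*$ with respect to $\omega_L$. This is a continuous,
non-increasing function of $L$.

Suppose that $h(\Lambda,L)>1/H$. By Minkowski's theorem, applied to $\Lambda$ and
to $\Lambda^*$, the product of their minimal lengths is at most $n$. So there is
$0\neq v\in\Lambda$ with $\omega_L(v)\leq(nH)^2$. There are only finitely many
non-zero integer vectors with $|v|\leq nH$, and $\theta$ vanishes on none of them.
Hence $h(\Lambda,L)\leq1/H$ for all large $L$.

Given $\Lambda_{i-1}$ and $L_{i-1}$, let $L_i$ be the least $L\geq L_{i-1}$ with
$h(\Lambda_{i-1},L)\leq1/H$. Let $p_i$ be a shortest non-zero element of
$\Lambda_{i-1}^*$ for $\omega_{L_i}$, and let $\Lambda_i$ be its kernel. Then $p_i$ is
onto $\bZ$. It extends to $\bZ^n$, since $\Lambda_{i-1}$ is a direct summand.

If $L_i>L_{i-1}$, then $h_i=1/H$ by continuity. This applies to $i=1$, because
$h(\bZ^n,0)=1$. Now suppose that $L_i=L_{i-1}$. The lattice $\Lambda_{i-1}^*$ is the
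orthogonal projection of $\Lambda_{i-2}^*$ along $p_{i-1}$. So $p_i$ has a lift to
$\Lambda_{i-2}^*$ of squared norm at most $h_i^2+h_{i-1}^2/4$. The minimality of
$p_{i-1}$ gives $h_i\geq(\sqrt3/2)h_{i-1}$. Thus
$(\sqrt3/2)^{i-1}/H\leq h_i\leq 1/H$ for all $i$, and (\ref{hi}) follows.

Finally,
$\vol_{L_i}(\Lambda_i)=h_i\vol_{L_i}(\Lambda_{i-1})
=\alpha_ih_i\vol_{L_{i-1}}(\Lambda_{i-1})$.
The first and last covolumes in this recursion equal $1$, which gives
(\ref{prod}). \qed

\medskip
We now transfer this flag to $F$. For $1\leq i\leq n$ put
$$Z_i=(p_i\otimes1)Y\,,\qquad F_0=F\,,\qquad F_i=F_{i-1}\cap\ker Z_i\,,\qquad
\rho_i=\dim F_{i-1}-\dim F_i\,.$$
Each $Z_i$ is a matrix over $\cA$, and $YF_i\subseteq\bC\Lambda_i\otimes\cH^b$. In
particular $F_n=F\cap\ker Y$, so $\sum_i\rho_i=\rho$. Let
$$\Delta_L=1+Y^*Y+L(\theta Y)^*(\theta Y)+L(\bar\theta Y)^*(\bar\theta Y)\,.$$
If we extend $\omega_L$ to $\bC^n\otimes\cH^b$ by the inner product of $\cH^b$, then
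$\langle\Delta_L\xi,\xi\rangle=\|\xi\|^2+\omega_L(Y\xi)$. For a subspace
$F'\subseteq\cH^a$, let $v_L(F')$ be one half of the logarithm of the determinant
of the compression of $\Delta_L$ to $F'$. This is a non-negative real number.

\begin{lemma}\label{step}
For $1\leq i\leq n$,
$$v_{L_i}(F_i)+\log\detp(Z_i|_{F_{i-1}})\leq
v_{L_{i-1}}(F_{i-1})+r\log\alpha_i+\rho_i\log h_i\,.$$
\end{lemma}
\proof
We first note that $\rk(\bar\theta Y|_F)=r$. The moments of
$Z_0^*Z_0+(\theta Y)^*(\theta Y)$ are real. They are also polynomials in
$\theta,\bar\theta$ with real coefficients, because $\tau$ is real on $\cA$. So
they do not change when $\theta$ is replaced by $\bar\theta$, and neither does the
dimension of the kernel $F\cap\ker\theta Y$.

Next we show that
\begin{equation}\label{grow}
v_{L_i}(F_{i-1})\leq v_{L_{i-1}}(F_{i-1})+r\log\alpha_i\,.
\end{equation}
On $\bC\Lambda_{i-1}$ we pass from $\omega_{L_{i-1}}$ to $\omega_{L_i}$ in two
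steps, adding first a multiple of $|\theta v|^2$ and then a multiple of
$|\bar\theta v|^2$. Each step $\omega\mapsto\omega'$ is a positive perturbation of
rank at most one. Hence $\omega\leq\omega'\leq\alpha\,\omega$, where $\alpha\geq1$ is
the ratio of the two Gram determinants. Let $\Delta$ and $\Delta'$ be the operators
on $F_{i-1}$ given by the forms $\|\xi\|^2+\omega(Y\xi)$ and
$\|\xi\|^2+\omega'(Y\xi)$. Then $\Delta\leq\Delta'\leq\alpha\Delta$ and
$\rk(\Delta'-\Delta)\leq r$. So $\Delta^{-1/2}\Delta'\Delta^{-1/2}$ lies between $1$
and $\alpha$, and differs from $1$ by an operator of rank at most $r$. It follows
that $\det\Delta'\leq\alpha^r\det\Delta$. The two values of $\alpha$ have product
$\alpha_i^2$, and (\ref{grow}) follows.

It remains to prove that
\begin{equation}\label{cut}
v_{L_i}(F_i)+\log\detp(Z_i|_{F_{i-1}})\leq v_{L_i}(F_{i-1})+\rho_i\log h_i\,.
\end{equation}
Write $F_{i-1}=F_i\oplus W$, so that $\dim W=\rho_i$. Let $\Sigma$ be the Schur
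complement on $W$ of the compression of $\Delta_{L_i}$ to $F_{i-1}$. Then
$$\tfrac12\log\det\Sigma=v_{L_i}(F_{i-1})-v_{L_i}(F_i)\,,\qquad
\langle\Sigma\xi,\xi\rangle=\min_{\eta\in F_i}
\langle\Delta_{L_i}(\xi+\eta),\xi+\eta\rangle\,.$$
For $\xi\in W$ and $\eta\in F_i$, the vector $Y(\xi+\eta)$ lies in
$\bC\Lambda_{i-1}\otimes\cH^b$. By the definition of $h_i$,
$$\|Z_i\xi\|^2=\|Z_i(\xi+\eta)\|^2\leq h_i^2\,\omega_{L_i}(Y(\xi+\eta))
\leq h_i^2\,\langle\Delta_{L_i}(\xi+\eta),\xi+\eta\rangle\,.$$
Thus the compression of $Z_i^*Z_i$ to $W$, which is injective, is at most
$h_i^2\Sigma$. Taking determinants gives (\ref{cut}). \qed

\section{The proof of Theorem \ref{forms}}

Add the inequalities of Lemma \ref{step} for $1\leq i\leq n$. Using (\ref{prod}) and
$v_{L_n}(F_n)\geq0$, we get
$$\sum_{i=1}^n\log\detp(Z_i|_{F_{i-1}})\leq v_0(F)+\sum_{i=1}^n(r-\rho_i)\log(1/h_i)\,.$$
By Proposition \ref{flag}, the left hand side is at least
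$-\log\detp Z_0\geq-a\log M$. On the right hand side,
$v_0(F)\leq\frac a2\log(1+M^2)\leq2a\log M$. Now (\ref{hi}) and $\sum\rho_i=\rho$ give
$$\rho\log H\leq rn(\log H+n)+3a\log M\,.\quad\qed$$

\section{Integral models}

We now construct the integer matrices that will replace the coefficients.

\begin{definition}
Let $2\leq q\leq s$ be integers and let $t\in K^m$. A {\bf $(q,s)$-model} of $t$ is
a tuple of integer $n'\times n$ matrices $J_1,\dots,J_m$ such that:
\begin{itemize}
\item $1\leq n\leq n'\leq(1+1/q)n$ and $n'\leq s$;
\item the entries of the $J_i$ have absolute value at most $e^s$;
\item there are $\lambda\in K^\times$ and $e^{3s^2}$-independent vectors
$\theta\in K^n$, $\theta'\in K^{n'}$ with $\theta'J_i=\lambda t_i\theta$ for all $i$.
\end{itemize}
\end{definition}

If $K=\bC$, then a model of $t$ is also a model of $\sigma(t)$ for every
$\sigma\in{\rm Aut}(\bC)$.

\begin{proposition}\label{model}
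For every $m$ there is an integer $\kappa$ with the following property. Let
$q\geq2$ be an integer, and let $K$ be a field whose characteristic is zero or
greater than $\exp(q^\kappa)$. Then every $t\in K^m$ has a $(q,s)$-model with
$s\leq q^\kappa$, which is also a $(q,s)$-model of some $t'\in\Qbar^m$.
\end{proposition}
\proof
Say that an integer polynomial has {\it size} at most $\sigma$ if its degree is at
most $\sigma$ and the sum of the absolute values of its coefficients is at most
$e^\sigma$. By Mahler's inequality \cite{Mahler}, a divisor of a non-zero
polynomial of size at most $\sigma$ in $\nu$ variables has size at most
$(\nu+1)\sigma$.

\smallskip\noindent
{\it Step 1: choosing a scale.} Let $b\geq2$ be an integer depending only on $m$, to
be fixed at the end. Put $\kappa=b^{m+1}$ and $\sigma_j=q^{b^j}$ for
$0\leq j\leq m+1$. Call $I\subseteq\{1,\dots,m\}$ {\it $j$-free} if no non-zero
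element of $\bZ[x_i:i\in I]$ of size at most $\sigma_j$ vanishes at $t$. The empty
set is $j$-free by the assumption on the characteristic. The largest cardinality of
a $j$-free set is non-increasing in $j$ and lies between $0$ and $m$. So it takes
the same value at $j$ and $j+1$ for some $j\leq m$. Fix a $(j+1)$-free set $I$ of
this cardinality, and put $\sigma=\sigma_j$ and $\cO=\bZ[x_i:i\in I]$.

Call a number {\it small} if it is at most $\sigma^{O(1)}$, where the exponent
depends on $m$ but not on $b$. Call a polynomial small if its size is small. Sums
and products of a small number of small polynomials are small, and so are divisors
of non-zero small polynomials. The same goes for determinants and products of a
small number of matrices of small order with small entries. Only finitely many
exponents occur below, and we take $b$ larger than all of them. Then
\begin{equation}\label{free}
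\mbox{no non-zero small element of $\cO$ vanishes at $t$.}
\end{equation}

\smallskip\noindent
{\it Step 2: a primitive element.} For $i\notin I$, the set $I\cup\{i\}$ is not
$j$-free. So some small irreducible $P_i\in\cO[x_i]$ vanishes at $t$. By
(\ref{free}), its degree $d_i$ in $x_i$ is positive, and its leading coefficient
$\ell_i\in\cO$ satisfies $\ell_i(t)\neq0$. The polynomial
$\widetilde P_i(z)=\ell_i^{d_i-1}P_i(z/\ell_i)\in\cO[z]$ is small and monic. It has
distinct roots, being irreducible over the fraction field of $\cO$. The ring
$$E=\cO[z_i:i\notin I]/(\widetilde P_i(z_i):i\notin I)$$
is free over $\cO$, with a monomial basis of small cardinality $N=\prod d_i$. It
maps to $K$ by $x_i\mapsto t_i$ and $z_i\mapsto\ell_i(t)t_i$.

Choose integers $0\leq c_i\leq N^2$ such that $y=\sum c_iz_i$ takes distinct values
on the $N$ tuples of roots of the $\widetilde P_i$. This is possible because we only
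have to avoid fewer than $N^2$ hyperplanes. Then $1,y,\dots,y^{N-1}$ are linearly
independent over $\cO$. The determinant $\Delta\in\cO$ of their coordinates is
non-zero and small. By Cramer's rule, $\Delta z_i=Q_i(y)$ for some small
$Q_i\in\cO[X]$.

The characteristic polynomial of multiplication by $y$ on $E$ is small and
annihilates $y$. So one of its monic irreducible factors $\Phi\in\cO[X]$ vanishes
when $x_i$ is sent to $t_i$ and $X$ to the image of $y$ in $K$. We obtain a domain
$D=\cO[X]/(\Phi)$ and a homomorphism $\ev:D\to K$. The ring $D$ is free over $\cO$
with basis $X^l$, $0\leq l<f$, where $f$ is the degree of $\Phi$ in $X$. Define
elements of $D$ by
$$g_0=\Delta\prod_{l\notin I}\ell_l\,,\qquad g_i=x_ig_0\ \ (i\in I)\,,\qquad
g_i=Q_i(X)\prod_{l\notin I,\ l\neq i}\ell_l\ \ (i\notin I)\,.$$
Then $\lambda=\ev(g_0)$ is non-zero by (\ref{free}), and $\ev(g_i)=\lambda t_i$ for
$1\leq i\leq m$.

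\smallskip\noindent
{\it Step 3: truncation.} Let $u\geq1$ be a small integer bounding the sizes of the
entries of the matrices of multiplication by $g_1,\dots,g_m$ on $D$. Let
$W\subset D$ be the $\bZ$-span of the monomials $x^\alpha X^l$ with $l<f$ and all
$\alpha_i<2mqu$. Define $W'\supseteq W$ in the same way with the bound $2mqu+u$.
Their ranks $n$ and $n'$ are small, since $q\leq\sigma$, and
$$n'/n\leq\Big(1+\frac1{2mq}\Big)^m\leq1+\frac1q\,.$$
Multiplication by $g_i$ maps $W$ into $W'$. Let $J_i$ be its matrix in the monomial
bases; its entries are bounded by $e^u$. Let $\theta$ and $\theta'$ list the values of
$\ev$ on the two bases. Then $\theta'J_i=\lambda t_i\theta$. The number
$s=\max(n',u,q)$ is small, so $s\leq\sigma^b\leq q^\kappa$.

Let $g\in W'$ be non-zero, with coordinates bounded by $e^{3s^2}$. The determinant
of multiplication by $g$ on $D$ is a small element of $\cO$. It is non-zero because
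$D$ is a domain, and it lies in $gD$ by the Cayley--Hamilton theorem. By
(\ref{free}), $\ev(g)\neq0$. So $\theta$ and $\theta'$ are $e^{3s^2}$-independent, and
the $J_i$ form a $(q,s)$-model of $t$.

Finally, $D$ is a finitely generated domain of characteristic zero. By the
Nullstellensatz there is a homomorphism $\ev':D\to\Qbar$ that does not vanish on the
product of $g_0$ and the finitely many elements $g$ just considered. The $J_i$ then
form a $(q,s)$-model of $t'$, where $t'_i=\ev'(g_i)/\ev'(g_0)$. \qed

\section{The proof of Theorem \ref{main}}

Let $J_1,\dots,J_m$ be a $(q,s)$-model of $t\in K^m$, where $q\geq m$. For square
matrices $A_1,\dots,A_m$ of equal order, write
$$A(t)=\sum_it_iA_i\,,\qquad \hA=\sum_iJ_i\otimes A_i\,,\qquad M=e^{3s}\,.$$
By the definition of a model,
\begin{equation}\label{inter}
(\theta'\otimes1)\hA=\lambda\,A(t)\,(\theta\otimes1)\,.
\end{equation}
The absolute row and column sums of each $J_i$ are at most $se^s$, and
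$mse^s\leq M$. So $\|\hA\|\leq M$ whenever all $\|A_i\|\leq1$. We compare the ranks of
$A(t)$ and $\hA$, first over an arithmetic ring and then over an arbitrary field.

\begin{proposition}\label{analytic}
Let $K=\bC$, and let the $A_i$ be $d\times d$ matrices of norm at most $1$ over an
arithmetic ring. Then
$$\Big|\dim(\ker A(t))-\frac1n\dim(\ker\hA)\Big|\leq\frac{12d}q\,.$$
\end{proposition}
\proof
Put $r=\rk A(t)$ and $\hat r=\rk\hA$. We must show that $|nr-\hat r|\leq12nd/q$. We
use Theorem \ref{forms} twice, with $a=nd$ and $H=e^{s^2}$. The independence
hypothesis holds because $n'H\leq e^{3s^2}$.

First take $Z_0=0$, $Y=\hA$ and the vector $\theta'$. By (\ref{inter}),
$\rk(\theta'Y)\leq r$. Hence
$$\hat r\leq n'r+\frac{n'^2d+9nds}{s^2}\leq nr+\frac{nd}q+\frac{11nd}s\,.$$
Next take $Z_0=\hA$, the identity of $\bC^n\otimes\cH^d$ as $Y$, and the vector
$\theta$. By (\ref{inter}), $\theta Y$ maps $\ker\hA$ into $\ker A(t)$. Hence
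$$nd-\hat r\leq n(d-r)+\frac{n^2d+9nds}{s^2}\leq n(d-r)+\frac{10nd}s\,.$$
Since $s\geq q$, the two inequalities prove the claim. \qed

\begin{proposition}\label{count}
Let $K$ be any field, and let the $A_i$ be $N\times N$ partial permutation matrices.
Then
$$\Big|\dim_K(\ker A(t))-\frac1n\dim_\bQ(\ker\hA)\Big|\leq\frac{7N}q\,.$$
\end{proposition}
\proof
We use two elementary facts about a linear map of rank $\rho$. If each input
coordinate ranges independently over $x$ values, then there are at least $x^\rho$
outputs. If each output coordinate takes at most $x$ values on some set of inputs,
then this set has at most $x^\rho$ outputs.

Put $r=\rk_KA(t)$, $\hat r=\rk_\bQ\hA$, $h=\lceil e^{s^2}\rceil$ and
$\Xi=\{0,\dots,h-1\}^{nN}$. The coordinates of the vectors in $\hA\,\Xi$ are integers
of absolute value at most $Mh$. Therefore
$$h^{\hat r}\leq|\hA\,\Xi|\leq(3Mh)^{\hat r}\,.$$
As $2Mh\leq e^{3s^2}$, the map $\theta'\otimes1$ is injective on $\hA\,\Xi$. So by
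(\ref{inter}), the set $\lambda A(t)(\theta\otimes1)\Xi$ has exactly $|\hA\,\Xi|$
elements. Each coordinate takes at most $(3Mh)^{n'}$ values on this set. The
coordinates of $(\theta\otimes1)\Xi$ range independently over $h^n$ values. Therefore
$$h^{nr}\leq|\hA\,\Xi|\leq(3Mh)^{n'r}\,.$$
Since $\log(3Mh)\leq(1+4/q)\log h$, we conclude that $nr\leq(1+4/q)\hat r$ and
$\hat r\leq(1+4/q)n'r\leq(1+7/q)nr$. The proposition follows from $r\leq N$ and
$\hat r\leq nN$. \qed

\medskip
Now let $A$ and $k$ be as in Theorem \ref{main}. Write $A=\sum_{i=1}^mt_iE_i\gamma_i$,
where the $E_i$ are matrix units, and put $A_i=E_i\gamma_i$. With $\kappa$ as in
Proposition \ref{model}, set
$$c=\frac1{\kappa+1}\,,\qquad q=\Big\lfloor\Big(\frac{\log k}{24}\Big)^c\Big\rfloor\,.$$
Choose $C=C(m)$ so large that $\e_k\geq1$ when $q<\max(m,2)$, and $\e_k\geq28/q$
otherwise. In the first case there is nothing to prove, because all the dimensions
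lie in $[0,d]$. So assume that $q\geq\max(m,2)$.

We have $k>\exp(q^\kappa)$. Proposition \ref{model} therefore gives a common
$(q,s)$-model of $t$ and of some $t'\in\Qbar^m$, with $s\leq q^\kappa$. Put
$A'=A(t')$. Form the matrix $\hA$ over $\bZ G$, and for a colored graph $B$ form the
integer matrix $\hA_B=\sum_iJ_i\otimes E_i\otimes u_{\gamma_i}$. With
$\psi(x)=(1-x/M^2)^k$, define
$$\Psi_\tau=\frac1n\Tr_\tau\psi(\hA^*\hA)\,,\qquad
\Psi_B=\frac{1}{n|V(B)|}\,{\rm trace}\,\psi(\hA_B^*\hA_B)\,.$$
We write $\Psi_G$ when $\tau$ is the indicator function of $\{1\}$.

By the choice of $q$, we have $k\geq M^8$ and $9\log M/\log k\leq2/q$. So Lemma
\ref{local} and Proposition \ref{analytic} show that
\begin{equation}\label{e1}
|\dim_\tau(\ker A(t''))-\Psi_\tau|\leq14d/q
\end{equation}
for every arithmetic character $\tau$ and every $t''\in\bC^m$ that has our model. This
covers $t''=t'$ and, if $K=\bC$, all $t''=\sigma(t)$. In the same way, Lemma
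\ref{local} and Proposition \ref{count} show that
\begin{equation}\label{e2}
|\dim_B(\ker A)-\Psi_B|\leq9d/q\,.
\end{equation}

It remains to compare the numbers $\Psi$. Let $x\in V(B)$ be $R$-similar. Then every
vertex within distance $2k\,w(A)$ of $x$ is $w(A)$-similar. So a product of at most
$2k$ factors $u_{\gamma_i}$, $u_{\gamma_i}^*$ sends $x$ to $\phi^x(\gamma)$, where
$\gamma$ is the corresponding product of the $\gamma_i^{\pm1}$. Hence the $nd$ diagonal
entries of $\psi(\hA_B^*\hA_B)$ at $x$ equal those of $\psi(\hA^*\hA)$ at $1\in G$. All
diagonal entries of both operators lie in $[0,1]$, so
\begin{equation}\label{e3}
|\Psi_B-\Psi_G|\leq d\,\delta_R(B)\,.
\end{equation}
In each row and each column of $\hA$, the $l^1$-norms of the entries add up to at
most $M$. So each diagonal entry of $\psi(\hA^*\hA)$ is an element of $\bR G$ of
$l^1$-norm at most $2^k$, supported in the $R$-ball. Hence
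\begin{equation}\label{e4}
|\Psi_\tau-\Psi_{\tau'}|\leq d\,2^k\max_{w(\gamma)\leq R}|\tau(\gamma)-\tau'(\gamma)|\,.
\end{equation}

Parts (a) and (c) follow from (\ref{e1}), (\ref{e2}) and (\ref{e3}), with $t''=t$ and
$t''=t'$ respectively. Part (b) follows from (\ref{e1}) and (\ref{e4}). Part (d)
follows from (\ref{e1}) applied to $\sigma(t)$ and to $t'$. \qed

\end{document}
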